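\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\cN}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\renewcommand{\Re}{\operatorname{Re}}

\title{Quasilinear theory from collisionless Vlasov--Poisson dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Quasilinear theory describes the relaxation of an electron beam by a diffusion equation for the particles, coupled to Landau's growth law for the waves. Its justification from the Vlasov--Poisson system has been debated for decades, because the relaxation takes much longer than the onset of chaotic particle motion.

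We derive the self-consistent quasilinear system from the one-dimensional Vlasov--Poisson system, for a weak, narrow, warm beam in a cold plasma. The dynamics has no collisions, no noise and no forcing, and the bulk plasma is not linearized. Randomness enters only through the initial wave phases and a static modulation of the ion density, which tends to zero faster than the relative velocity spread of the beam. Convergence holds on every kinetic time interval on which the quasilinear solution is smooth, and we give a class of large data for which it is globally smooth. As a consequence, the collisionless dynamics forms the plateau given by the least concave majorant construction of Huang and Gamba. The proof uses position as the evolution variable and shows that the fine structure of the beam cannot resonate with a plasma frequency that it has not yet encountered.

\vspace{6pt}\textbf{Keywords:} Vlasov--Poisson system, quasilinear theory, weak turbulence, bump-on-tail instability, kinetic limit
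\end{abstract}

\section{Introduction}

A weak electron beam sent through a plasma excites Langmuir waves. According to Vedenov, Velikhov and Sagdeev \cite{VVS} and Drummond and Pines \cite{DP}, these waves make the beam diffuse in velocity until its distribution has become flat, and at that point they stop growing. The equations expressing this scenario form the quasilinear, or weak turbulence, model.

In one dimension the model itself is now fairly well understood. Starting from a reduction of Ivanov and Rudakov \cite{IR}, Huang and Gamba \cite{HG} constructed global weak solutions and identified the final plateau. Porteous, Gamba and Huang \cite{PGH} treated rough data and proved smoothing.

Whether solutions of the Vlasov--Poisson system obey the model is a different matter; see Bardos and Besse \cite{BB1,BB2}. Diffusion limits are known when the force is a prescribed random field \cite{KP,PV,EP,BB1}, and when noise is added to the equation \cite{FL}. For the self-consistent collisionless problem, Guo and Strauss \cite{GS} proved that unstable equilibria are left, without describing the subsequent relaxation. Among physicists the answer has been controversial. Laval and Pesme \cite{LP} argued that mode coupling invalidates the theory, and the ensuing debate is reviewed in \cite{BEEB}.

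The difficulty is that the relaxation lasts far longer than the Dupree time \cite{Du}, after which the trajectories are chaotic. The distribution develops fine structure, which no dissipation removes. This structure can radiate waves, and the field that a particle meets is not independent of the past.

In the first part of this paper we derive both quasilinear equations from the collisionless Vlasov--Poisson system, for kinetic times of arbitrary length. To our knowledge this is the first such derivation. The setting is a narrow beam in a cold plasma. The ion density is constant on long cells, apart from thin smooth transitions, and varies randomly from cell to cell by a vanishingly small amount. The proof rests on three observations.
\begin{enumerate}[label=(\roman*)]
\item Cold electrons are harmonic oscillators in Lagrangian variables \cite{Da}, and the beam overtakes them in order. The dynamics is therefore exactly causal in \emph{space}, and the beam entering a cell is independent of the plasma frequency of that cell.
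\item By Plancherel's theorem in that frequency, together with velocity averaging, the fine structure of the beam radiates a negligible amount of energy into the cell, however chaotic its history has been.
\item Within one cell, second-order perturbation theory is then sufficient. The local error is small enough to be summed over all the cells that the beam crosses.
\end{enumerate}
Position is a customary evolution variable in the theory of traveling wave tubes. Step (ii) borrows from Wegner's averaging over a single random parameter \cite{We} and from the averaging lemmas of \cite{GLPS}. The effect of stronger inhomogeneities, which do modify the relaxation, has been studied in the physics literature since \cite{Ry}.

The second part combines the derivation with the variational argument of \cite{HG}, and shows that the Vlasov--Poisson beam reaches the predicted plateau.

Section~\ref{sec:bg} recalls the two systems and Section~\ref{sec:main} states the results. In Part~I, Section~\ref{sec:apriori} constructs the microscopic solution, Section~\ref{sec:res} bounds the radiation, Section~\ref{sec:fixed} passes to the limit for a fixed cell length, and Section~\ref{sec:long} removes that restriction. Part~II consists of Section~\ref{sec:plateau}. Global smooth solutions of the limit system are obtained in the Appendix.

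\section{Background}\label{sec:bg}

For a cold plasma, the one-dimensional quasilinear model takes the form $\partial_t f=\partial_p(\gamma u\,\partial_pf)$, $\partial_tu=\gamma u\,\partial_pf$ with $\gamma(p)=p^2$; see \cite{IR,HG}. Here $u$ is the wave spectrum, written as a function of the phase velocity. In a narrow velocity window $\gamma$ is constant to leading order. After centering and rescaling, the model becomes
\begin{equation}\label{QL}
 \partial_\tau f=\partial_p(u\,\partial_pf),\qquad \partial_\tau u=u\,\partial_pf,\qquad p\in\R .
\end{equation}

We also need the amplitude form of the second equation. For functions of $y$ and of $p$ respectively, put
\[
 \widehat A(p)=\int A(y)e^{ipy}\,dy,\qquad \widetilde f(\eta)=\int f(p)e^{-i\eta p}\,dp .
\]
Define the causal convolution
\begin{equation}\label{K}
 K[f]A(y)=\frac{i}{2\pi}\int_0^\infty\eta\,\widetilde f(\eta)\,A(y-\eta)\,d\eta .
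\end{equation}
Then $\widehat{K[f]A}=(P_+\partial_pf)\widehat A$, where $P_+$ is the projection onto positive frequencies. For real $f$ we have $2\Re P_+\partial_pf=\partial_pf$. Thus $\partial_\tau A=K[f]A$ implies that $u=|\widehat A|^2$ solves the second equation of \eqref{QL}.

The microscopic model is the Vlasov--Poisson system for electrons in a fixed ion density $N(x)$, with $x\in\R$:
\begin{equation}\label{VP}
 \partial_tf_e+v\,\partial_xf_e+F\,\partial_vf_e=0,\qquad
 \partial_xF=\int f_e\,dv-N,\qquad \partial_tF=\beta-\int vf_e\,dv .
\end{equation}
The last relation is Amp\`ere's law, with $\beta$ the unperturbed current. It serves only to fix the function of $t$ that Poisson's equation leaves free. The distribution $f_e$ is the sum of a cold (monokinetic) bulk and a beam $\beta f_b$.

\section{Scaling and main results}\label{sec:main}

We make the following assumptions on the macroscopic data.
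\begin{enumerate}[label=\textup{(H\arabic*)},leftmargin=*]
\item $f_0\in C_c^\infty(\R)$, $f_0\geq0$ and $\int f_0=1$.
\item $u_0=|\widehat{A_*}|^2$ for some $A_*\in\mathcal S(\R)$.
\item System \eqref{QL} has a solution $(f,u)$ on $[0,T]$ with data $(f_0,u_0)$, such that $f\in C([0,T];H^k(\R))$ for all $k$.
\end{enumerate}
By Proposition~\ref{prop:global} in the Appendix, (H3) holds for every $T$ if $u_0>0$ and the derivatives of $\log u_0$ of all positive orders are bounded. No smallness or stability is assumed.

The microscopic data depend on a large number $w$ and on two small numbers $\eps$ and $\Delta$. We set
\begin{equation}\label{scaling}
 0<\Delta\leq\eps^5,\qquad \kappa=\eps^2\Delta,\qquad \beta=\kappa\Delta^2/\pi,\qquad \mu=\eps^{1/4}\Delta .
\end{equation}
Here $\Delta$ is the velocity spread of the beam, $\kappa$ is the growth rate, and $\tau=\kappa t$ is the kinetic time. The cells are the intervals $[x_n,x_{n+1}]$, where $x_n=nw/\Delta$ and $n\in\mathbb Z$.

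\emph{Ions.} Let $\omega_n$ be independent and uniformly distributed on $[1,1+\mu]$. Fix a smooth $\Theta:\R\to[0,1]$, equal to $0$ on $(-\infty,\frac12]$ and to $1$ on $[1,\infty)$. Put
\[
 N(x)=\omega(x)^2,\qquad
 \omega(x)=\omega_{n-1}+(\omega_n-\omega_{n-1})\,\Theta\big(\eps^{-3}\Delta(x-x_n)\big)\quad\text{on }[x_n,x_{n+1}].
\]

\emph{Beam.} We use the variables
\[
 v=\frac1{1-\Delta p},\qquad g(t,x,p)=\Delta v^3f_b(t,x,v),
\]
so that $g\,dp=vf_b\,dv$. Since $v=1+\Delta p+O(\Delta^2p^2)$, the function $g$ is the rescaled velocity distribution. Initially the beam is homogeneous, with $g(0,x,p)=f_0(p)$. Its density is $\rho_0=\int(1-\Delta p)f_0\,dp$.

\emph{Bulk and waves.} The cold sheet with label $a\in\R$ has mass $(N(a)-\beta\rho_0)\,da$ and position $a+\xi(t,a)$. Let $J$ be the set of integers in $[\sqrt w,w-\sqrt w]$. Let $\chi_w:\R\to[0,1]$ be smooth, equal to $1$ on $[1,w-1]$ and supported in $[\frac12,w-\frac12]$. Take independent uniform phases $\vartheta_{n,j}$, independent also of the frequencies $\omega_n$. For $a\in[x_n,x_{n+1}]$ we prescribe
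\[
 (\xi+i\xi_t)(0,a)=-\eps\Delta^2\cA_n\big(\Delta(a-x_n)\big)e^{i(a-x_n)},\qquad
 \cA_n(y)=2\sqrt{\frac w{|J|}}\,\chi_w(y)\sum_{j\in J}e^{i\vartheta_{n,j}}A_*(y-j).
\]
The initial field is the solution of Poisson's equation given by $F(0,a+\xi)=-\int_a^{a+\xi}N+\beta\rho_0\xi$.

The data are thus a small random-phase superposition of wave packets, added to an exact steady state. Their law is invariant under translation by one cell. The wave spectrum of the cell $n=0$, at the resonant wave number $1/v$, is
\begin{equation}\label{U}
 U(\tau,p)=\frac1{4w\eps^2\Delta^2}\Big|\int_0^{x_1}(\xi+i\xi_t)(\tau/\kappa,a)\,e^{-i(1-\Delta p)a}\,da\Big|^2 .
\end{equation}
By the ergodic theorem, $\EE U$ is almost surely the average of this spectrum over all cells.

\begin{theorem}[Collisionless quasilinear limit]\label{thm:A}
Assume \textup{(H1)--(H3)} and let $w$ be large. For all sufficiently small $\eps$ and all $\Delta\leq\eps^5$, system \eqref{VP} has a solution up to time $T/\kappa$. For every $\tau\in[0,T]$, $\varphi\in C_c^\infty(\R)$ and $r\geq1$,
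\begin{align}
 \EE\Big|\kappa\int_0^{\tau/\kappa}\!\!\int\varphi(p)\,g(t,0,p)\,dp\,dt-\int_0^\tau\!\!\int\varphi f\,dp\,d\tau'\Big|
 &\leq C_rw^{-r}\|\varphi\|_{L^2}+C_{w,\varphi}\,\eps^{1/26},\label{main1}\\
 \|\EE U(\tau)-u(\tau)\|_{L^1(\R)}&\leq C_rw^{-r}+C_w\,\eps^{1/26}.\label{main2}
\end{align}
The constants do not depend on $\eps$, $\Delta$ or $\tau$, and $C_r$ does not depend on $w$. The same bounds hold in every cell. In particular, both errors tend to zero if $\eps\to0$ and $w\to\infty$ slowly enough.
\end{theorem}

\begin{remark}
The scaling \eqref{scaling} amounts to $\beta^{1/3}\ll\Delta\lesssim\beta^{5/17}$, and the first inequality is the classical condition for a weak warm beam. The kinetic time $1/\kappa$ exceeds the Dupree time $\beta^{-1/3}$ by a factor of order $\eps^{-4/3}$. The ion modulation satisfies $\kappa\ll\mu\ll\Delta$. It is too weak to shift the resonance or to appear in \eqref{QL}, but it dephases different cells many times during one growth time. The proof needs this dephasing, and we make no claim for $N\equiv1$.
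\end{remark}

\subsection{The second main result: formation of the plateau}

Let $0\leq u_*\in C_c^\infty(\R)$ be positive exactly on a bounded open interval $I$. Put $h_0=f_0-u_*'$. On $I$, let $f_\infty$ be the derivative of the least concave majorant of a primitive of $h_0$. Outside $I$, let $f_\infty=f_0$. This is the equilibrium identified in \cite{HG}. It is non-increasing on $I$, and it is constant on every interval on which the majorant lies strictly above the primitive.

\begin{theorem}[Collisionless plateau formation]\label{thm:B}
Assume \textup{(H1)}, and take $\widehat{A_*}=(u_*+\delta\operatorname{sech}p)^{1/2}$ with $\delta>0$. Then, for every $\varphi\in C_c^\infty(\R)$,
\[
 \lim_{\tau\to\infty}\ \limsup_{\delta\to0}\ \limsup_{w\to\infty}\ \limsup_{\eps\to0}\ \sup_{\Delta\leq\eps^5}\ 
 \EE\Big|\kappa\int_{\tau/\kappa}^{(\tau+1)/\kappa}\!\!\int\varphi\,g(t,0,p)\,dp\,dt-\int\varphi f_\infty\,dp\Big|=0 .
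\]
\end{theorem}

\part{Derivation of the quasilinear system}

In Sections~\ref{sec:apriori}--\ref{sec:fixed} the number $w$ is fixed. Constants in $\lesssim$ and $O(\cdot)$ may depend on $w$, the time horizon, the macroscopic data and the stated norms of test functions. They never depend on $\eps$, $\Delta$ or the realization.

\section{Lagrangian solutions and uniform estimates}\label{sec:apriori}

We extend the beam to $t<0$ by free streaming, setting $F=0$ there. Let $z$ label the beam electrons, with mass measure $dz$, and let $t_z(x)$ be the time at which $z$ passes the point $x$. Put $E=F/\Delta^2$. Let $\mathcal F_n$ be the $\sigma$-algebra generated by the variables $\omega_m$ and $\vartheta_{m,j}$ with $m<n$.

\begin{lemma}[Existence, causality and a priori bounds]\label{lem:apriori}
Fix $T_0$. For small $\eps$, system \eqref{VP} has a unique solution on $[0,T_0/\kappa]$ with Lipschitz force and non-crossing sheets. It has the following properties.
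\begin{enumerate}[label=\textup{(\alph*)}]
\item $|\xi|+|\xi_t|+|F|\lesssim\Delta^2$ and $0\leq g\lesssim1$. On the support of $g$ we have $|p|\lesssim\eps^{-2}$.
\item For every $x$ and every interval $I\subset[-1,T_0]$, the beam mass passing $x$ while $\kappa t\in I$ is $\kappa^{-1}(|I|+O(\eps^3))$.
\item The function $g(\cdot,x_n,\cdot)$ is $\mathcal F_n$-measurable.
\item For $t\geq0$ there is a function $Z$ such that, with $\omega=\omega(x)$,
\begin{gather*}
 Z(t,x)=-\Delta^{-2}(\xi+i\xi_t)(t,x)+O(\eps^3),\qquad E(t,x)=\Re Z(t,x)+O(\eps^3),\\
 Z(t,x)e^{i\omega t}=Z(0,x)-\frac\kappa\pi\int_{0<t_z(x)\leq t}e^{i\omega t_z(x)}\,dz+O(\eps^3).
\end{gather*}
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Q(t,a)$ be $\rho_0\xi(0,a)+t$ minus the beam mass that overtakes the sheet $a$ during $[0,t]$. Write $\rho_b=\int f_b\,dv$. As long as the sheets do not cross, the field equations are equivalent to
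\begin{equation}\label{sheet}
 \xi_{tt}=F(t,a+\xi)=-\int_a^{a+\xi}N+\beta Q,\qquad\text{and}\qquad Q_a=(1+\xi_a)\rho_b(t,a+\xi)-\rho_0 .
\end{equation}

\emph{Step 1: construction.} We iterate on the pair consisting of $\xi$ and the force on the sheets, both Lipschitz in $a$. Given this pair, move the beam in the resulting field and compute $Q$. Then solve the ordinary differential equation \eqref{sheet}, and take the new $\xi_{tt}$ as the new force. The formula for $Q_a$ shows that Lipschitz bounds are preserved on a short time interval. Displacing all trajectories and sheets by at most $d$ changes $Q$ by at most $C\|\rho_b\|_\infty d$. Hence the iteration contracts in the supremum norm on a short interval. The solution continues as long as the bounds of Step~2 hold.

Every beam electron is faster than every sheet, so it meets the sheets in the order of their labels. Consequently each iterate, restricted to the labels $\leq a$, is determined by the preceding iterate on those labels. The solution on these labels therefore depends only on their initial data, and on $N$ in the region they visit. The data on $(-\infty,x_n+1]$ are $\mathcal F_n$-measurable, which gives (c).

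\emph{Step 2: bounds.} Suppose that $|\xi|+|\xi_t|+|\xi_a|\leq\Delta^{3/2}$, and that $|p|\leq P$ on the beam, with $1\leq P\leq\eps^{-3}$. Along a beam trajectory, $t-x$ changes by $O(\Delta P/\kappa)$. The beam is initially homogeneous, with density $1+O(\Delta)$. So the mass that passes a given point, or a given sheet, while $\kappa t\in I$ is
\begin{equation}\label{mass}
 \kappa^{-1}\big(|I|+O(\Delta P)\big).
\end{equation}
In particular $\kappa|Q|\lesssim\Delta P$ and $\kappa\int|Q_t|\,dt\lesssim1$.

With $\omega=\omega(a)$, set
\[
 Z=\Delta^{-2}(-\omega^2\xi+\beta Q-i\omega\xi_t).
\]
Since $|N'|\lesssim\mu\Delta\eps^{-3}\leq\Delta$, equation \eqref{sheet} gives $\Delta^{-2}\xi_{tt}=\Re Z+O(\Delta^2)$ and
\begin{equation}\label{Zeq}
 \partial_t(Ze^{i\omega t})=\frac\kappa\pi\,Q_t\,e^{i\omega t}+O(\Delta^2).
\end{equation}
The remainder integrates to $O(\Delta^2/\kappa)=O(\eps^3)$. Hence $|Z|\lesssim1$, and $|\xi|+|\xi_t|+|F|\lesssim\Delta^2$.

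Velocities now change by at most $C\Delta^2/\kappa=C\Delta\eps^{-2}$, so we may take $P\lesssim\eps^{-2}$. Since $f_b$ is constant along trajectories, $g\lesssim1$ and $\rho_b\lesssim\eps^{-2}$. Differentiating \eqref{sheet} in $a$ gives $\xi_{att}+\omega^2\xi_a=O(\Delta^3)$. Therefore
\[
 |\xi_a|+|\partial_xF|\lesssim\Delta^2\eps^{-2}\leq\Delta^{8/5}.
\]
All the assumed bounds are strictly improved, so they persist. This proves (a). Moreover $\Delta P\lesssim\eps^3$, so \eqref{mass} gives (b).

\emph{Step 3: proof of (d).} The first formula follows from $\kappa|Q|+\mu\lesssim\eps^3$. The second follows from $F(t,x)=\xi_{tt}(t,x)+O(\Delta^4\eps^{-2})$. For the third, integrate \eqref{Zeq}. The term $t$ in $Q$ contributes $O(\kappa)$. The time at which an electron overtakes the sheet $x$ differs from $t_z(x)$ by $O(\Delta^2)$. By (b), replacing one time by the other costs $O(\eps^3)$.
\end{proof}

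In the variable $y=\Delta x$, the Vlasov equation for the beam is exactly
\begin{equation}\label{geq}
 \partial_yg+(\Delta^{-1}-p)\,\partial_tg+\partial_p(Ev^{-3}g)=0,
\end{equation}
and $v=1+O(\eps^3)$ on the support of $g$.

\section{Absence of resonant emission}\label{sec:res}

\subsection{Passage through one cell}

By stationarity it suffices to study the cell $0\leq y\leq w$. From now on $\omega$ stands for $\omega_0$, and $\|\cdot\|$ is the norm of $L^2(0,w)$.

Label an electron by its entrance time and velocity, $z=(\theta,p)$, and put
\[
 \sigma_z=\kappa\theta,\qquad d\nu=\kappa\,g(\theta,0,p)\,d\theta\,dp .
\]
Let $\lambda$ be the image of $\nu$ under $z\mapsto\sigma_z$. By Lemma~\ref{lem:apriori}(b),
\begin{equation}\label{lambda}
 \lambda(I)=|I|+O(\eps^3)\quad\text{for all intervals }I\subset[-1,T+1].
\end{equation}
Let $p_z(y)$ be the value of $p$ at position $y$, and let $\theta_z(y)=t_z(y/\Delta)-y/\Delta$ be the retarded time. Then
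\[
 \theta_z'=-p_z,\qquad p_z'=Ev^{-3},\qquad \kappa\theta_z(y)=\sigma_z+O(\Delta).
\]
For $\sigma\geq0$, define the wave amplitude
\begin{equation}\label{B}
 B(\sigma,y)=B_0(y)-\frac1\pi\int_{0<\sigma_z\leq\sigma}e^{i\omega\theta_z(y)}\,d\nu(z),
\end{equation}
where
\[
 B_0(y)=Z(0,y/\Delta)e^{-i\omega y/\Delta}-\frac1\pi\int_{-\eps^2y<\sigma_z\leq0}e^{i\omega\theta_z(y)}\,d\nu
 =\eps\cA_0(y)+O(\eps^{5/4}).
\]
The last estimate uses $(\omega-1)/\Delta\leq\eps^{1/4}$. Clearly $|B|\lesssim1$.

For $\eps^3\leq y\leq w$, $t\geq0$ and $\sigma\geq0$, Lemma~\ref{lem:apriori}(d) and \eqref{lambda} give
\begin{equation}\label{ZB}
 Z(t,y/\Delta)\,e^{i\omega\theta}=B(\sigma,y)+O(\eps^3+|\kappa\theta-\sigma|),\qquad \theta=t-y/\Delta .
\end{equation}
On the transition layer $0\leq y\leq\eps^3$ we use only $|E|\lesssim1$. Set
\[
 b(\sigma)=\|B(\sigma)\|,\qquad b_*=\eps+\sup_{0\leq\sigma\leq T}b(\sigma).
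\]

\begin{lemma}[Second-order expansion]\label{lem:exp}
Let $z=(\theta,p)$ with $0<\sigma_z\leq T$. Write $B=B(\sigma_z,\cdot)$, extended by zero, and $b=b(\sigma_z)$. Put $\Lambda(y)=\int_0^y(y-y')B(y')e^{ipy'}dy'$. Then
\begin{equation}\label{exp1}
 e^{i\omega\theta_z(y)}=e^{-ipy}\Big(e^{i\omega\theta}-\frac i2\Lambda(y)-\frac i2e^{2i\omega\theta}\,\overline{\Lambda(y)}\Big)+O(b^2+\eps^3).
\end{equation}
For real $\varphi\in C_b^3(\R)$,
\begin{equation}\label{exp2}
 \varphi(p_z(w))-\varphi(p)=\varphi'\Re\big(e^{-i\omega\theta}\widehat B\big)+\frac14\partial_p\big(|\widehat B|^2\varphi'\big)+\Re\big(e^{-2i\omega\theta}\Gamma\big)+O(b^3+\eps^3),
\end{equation}
where
\[
 \Gamma=\int_0^w\!\!\int_0^w B(y)B(y')e^{ip(y+y')}\Big[\frac i2(y-y')_+\varphi'(p)+\frac14\varphi''(p)\Big]dy\,dy'.
\]
\end{lemma}

\begin{proof}
By \eqref{ZB},
\begin{equation}\label{kick}
 p_z(y)=p+\int_0^y\Re\big(B(y')e^{-i\omega\theta_z(y')}\big)\,dy'+O(\eps^3).
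\end{equation}
Hence $\theta_z(y)=\theta-py+O(b+\eps^3)$. Insert this into \eqref{kick} and integrate once more, using $(\omega-1)p=O(\eps^3)$. We obtain
\[
 \theta_z(y)=\theta-py-\Re\big(e^{-i\omega\theta}\Lambda(y)\big)+O(b^2+\eps^3),
\]
which gives \eqref{exp1}. Now insert \eqref{exp1} into \eqref{kick} and apply Taylor's formula to $\varphi$. The non-oscillating terms combine as in \eqref{exp2}, because
\[
 \Re\int_0^w\frac i2\,B(y)e^{ipy}\,\overline{\Lambda(y)}\,dy=\frac14\partial_p|\widehat B|^2 .\qedhere
\]
\end{proof}

\subsection{The radiated amplitude}

For a real, bounded, Lipschitz weight $\psi(\sigma,p)$, an interval $I$ and $j=0,1,2$, define
\[
 M_j^\psi(I,\eta)=\int_{\sigma_z\in I}\psi(\sigma_z,p)\,e^{ij\omega\theta-i\eta p}\,d\nu,\qquad
 M_j^\psi(\sigma,\eta)=M_j^\psi((0,\sigma],\eta).
\]
The superscript is omitted when $\psi=1$. By \eqref{B} and \eqref{exp1}, $-M_1/\pi$ is the wave that the incoming beam would radiate if it crossed the cell freely.

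Choose the integer $L$ with $\eps^3/2<2^{-L}\leq\eps^3$. Let $\mathcal D$ be the family of dyadic subintervals of $(0,T]$ of generation at most $L$. Set
\[
 \cN^\psi=\eps^3+\Big(L\sum_{j=1,2}\sum_{I\in\mathcal D}\int_0^{2w}|M_j^\psi(I,\eta)|^2\,d\eta\Big)^{1/2}.
\]

\begin{lemma}[Pathwise bounds]\label{lem:path}
For $0\leq\sigma\leq T$ and $j=1,2$,
\begin{gather}
 \|M_j^\psi(\sigma,\cdot)\|_{L^2(0,2w)}\lesssim\cN^\psi,\label{RM}\\
 \Big|\int_0^w\!\!\int_0^\sigma M_1(\sigma',y)\,\overline{M_1^\psi}(d\sigma',y)\,dy\Big|\lesssim\cN\cN^\psi+\eps^3.\label{area}
\end{gather}
Moreover $b_*\lesssim\min(1,\eps+\cN)$. The function $R=B+M_1/\pi$ has supremum and total variation in $\sigma$ bounded by $Cb_*$, uniformly in $y$.
\end{lemma}

\begin{proof}
Up to a set of $\lambda$-measure $O(\eps^3)$, the interval $(0,\sigma]$ is a union of members of $\mathcal D$, at most one from each generation. The Cauchy--Schwarz inequality gives \eqref{RM}, as in the Rademacher--Menshov theorem.

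The quantity in \eqref{area} is an integral over pairs $0<\sigma''<\sigma'\leq\sigma$. Pairs lying in the same interval of generation $L$ contribute $O(\eps^3)$, by \eqref{lambda}. For every other pair there is exactly one $I\in\mathcal D$ whose left half $I^-$ contains $\sigma''$ and whose right half $I^+$ contains $\sigma'$. The remaining contribution is therefore at most
\[
 \sum_I\|M_1(I^-)\|\,\|M_1^\psi(I^+\cap(0,\sigma])\| .
\]
The terms with $I^+\subset(0,\sigma]$ are bounded by Cauchy--Schwarz. Among the others, at most one in each generation is nonzero. For these we apply \eqref{RM} to the second factor, and Cauchy--Schwarz over the generations to the first. This proves \eqref{area}.

Finally, \eqref{B} and \eqref{exp1} give $|R(0,y)|\lesssim\eps$ and $|R(d\sigma,y)|\lesssim(b(\sigma)+\eps^3)\lambda(d\sigma)$. Thus $b(\sigma)\lesssim\eps+\cN+\int_0^\sigma b\,d\lambda$, and Gr\"onwall's lemma concludes the proof.
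\end{proof}

The next proposition is the key step. The waves have amplitude $\eps$, and it shows that the radiation is smaller.

\begin{prop}[Non-resonance]\label{prop:nonres}
We have $\EE(\cN^\psi)^2\lesssim\eps^{2+1/13}$. The constant depends on $\psi$ only through its $W^{1,\infty}$ norm.
\end{prop}

\begin{proof}
Let $0\leq\chi\leq1$ be smooth, supported in $(-1,T+1)$ and equal to $1$ on $[0,T]$. Put
\[
 G(y,t,p)=\chi(\kappa t)\psi(\kappa t,p)\,g(t,y/\Delta,p),\qquad
 \rho(t,\eta)=\int G(0,t,p)e^{-i\eta p}\,dp .
\]
By Lemma~\ref{lem:apriori}(a) and (b), we have $|\rho|\lesssim\eps^{-2}$ and $\kappa\|G(y)\|_{L^2(\R^2)}^2\lesssim1$.

\emph{Step 1: averaging over the frequency.} Let $\Pi$ be a Fourier multiplier in $t$. We take its symbol smooth, with values in $[0,1]$, equal to $1$ for $\frac34\leq|\Omega|\leq\frac52$, and supported in $\mathcal O=\{\frac12\leq|\Omega|\leq3\}$. For $I\in\mathcal D$,
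\[
 M_j^\psi(I,\eta)=\kappa\int_{\kappa t\in I}\rho(t,\eta)\,e^{ij\omega t}\,dt .
\]
For $j=1,2$, the function $e^{ij\omega t}(1-\Pi)\rho$ is $O(\eps^{-2})$ and has no frequencies in $(-\frac14,\frac14)$. Its integral over any interval is therefore $O(\eps^{-2})$ (Bohr's inequality). It contributes $O(\Delta)$ to each $M_j^\psi(I,\eta)$, and hence $O(L\eps^{-3}\Delta^2)=O(\eps^6)$ to $(\cN^\psi)^2$.

By Lemma~\ref{lem:apriori}(c), $\rho$ is independent of $\omega$. The density of $\omega$ is at most $1/\mu$, so Plancherel's theorem gives
\[
 \EE\Big[\Big|\kappa\int_{\kappa t\in I}\Pi\rho\;e^{ij\omega t}\,dt\Big|^2\,\Big|\,\mathcal F_0\Big]
 \leq\frac{2\pi\kappa^2}\mu\int_{\kappa t\in I}|\Pi\rho|^2\,dt .
\]
Let $H(y,\Omega,\eta)=\iint Ge^{-i\Omega t-i\eta p}\,dt\,dp$. Summing over $I$, and using $\kappa/\mu=\eps^{7/4}$, we find
\begin{equation}\label{NV}
 \EE(\cN^\psi)^2\lesssim L^2\eps^{7/4}V+\eps^6,\qquad
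 V=\kappa\,\EE\int_{\mathcal O}\int_0^{2w}|H(0,\Omega,\eta)|^2\,d\eta\,d\Omega .
\end{equation}
Plancherel's theorem also gives $V\lesssim1$. Apply this bound with $\psi=1$ and with $T+1$ in place of $T$. By Lemma~\ref{lem:path}, we get $\EE b_*^2\lesssim L^2\eps^{7/4}$ on the longer time interval. Together with \eqref{ZB}, this yields
\begin{equation}\label{crude}
 \kappa\,\EE\int_0^w\!\!\int_{-1<\kappa t<T+1}\int E^2g\,dp\,dt\,dy\lesssim L^2\eps^{7/4}.
\end{equation}
Here the transition layer contributes $O(\eps^3)$. Electrons with $\sigma_z\leq0$ feel a field $O(\eps)$ outside that layer.

\emph{Step 2: averaging over the velocity.} By \eqref{geq},
\[
 \partial_yG+(\Delta^{-1}-p)\partial_tG=G_1-\partial_pG_2,\qquad
 |G_1|+|G_2|\lesssim(\eps^2+|E|)\,g\,\mathbf 1_{\{-1<\kappa t<T+1\}} .
\]
Therefore $(\partial_y+\Omega\partial_\eta+i\Omega/\Delta)H=S$, where $S=H_1-i\eta H_2$ and $H_1,H_2$ are the transforms of $G_1,G_2$. Integration along characteristics gives, for each integer $k\geq1$,
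\[
 |H(0,\Omega,\eta)|\leq|H(-kw,\Omega,\eta-\Omega kw)|+\int_0^{kw}|S(-y,\Omega,\eta-\Omega y)|\,dy .
\]
We square this inequality, multiply by $\kappa$, integrate over $\mathcal O\times[0,2w]$, take expectations, and average over $1\leq k\leq k_*$.

By stationarity, $H(-kw,\cdot,\cdot)$ has the same law as $H(0,\cdot,\cdot)$. For fixed $\Omega\in\mathcal O$, each point lies in at most five of the intervals $[0,2w]-\Omega kw$. So the first term contributes $O(1/k_*)$.

In the second term $|\eta-\Omega y|\lesssim k_*$, and the integral runs over at most $k_*$ cells. By Cauchy--Schwarz, stationarity, the bound $g^2\lesssim g$ and \eqref{crude}, it contributes $O(k_*^4L^2\eps^{7/4})$.

Taking $k_*\approx\eps^{-1/3}$ gives $V\lesssim\eps^{1/3}$. Then \eqref{NV} yields $\EE(\cN^\psi)^2\lesssim L^2\eps^{25/12}$, and $L\lesssim\log(1/\eps)$.
\end{proof}

\section{Convergence for cells of fixed length}\label{sec:fixed}

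\subsection{The cell system}

Let $P$ denote multiplication by $\mathbf 1_{[0,w]}$. At fixed $w$, the limit will be described by
\begin{equation}\label{cell}
 \partial_\tau A_j=PK[f^w]A_j,\qquad
 \partial_\tau f^w=\partial_p(u^w\partial_pf^w),\qquad
 u^w=\frac1{|J|}\sum_{j\in J}|\widehat A_j|^2,
\end{equation}
with $A_j(0)=\chi_wA_*(\cdot-j)$ and $f^w(0)=f_0$. Each $A_j$ is supported in $[0,w]$.

\begin{lemma}\label{lem:cell}
System \eqref{cell} has a global solution. For all $k$ it satisfies $A_j\in C^1_\tau L^2$, $u^w\in C^1_\tau C_b^k$ and $f^w\in C_\tau H^k$, and $f^w(\tau)$ is a probability density. The backward propagator $\cP_{s,s'}$, $s\leq s'$, of the operator $\partial_p(u^w\partial_p)$ is bounded on $C_b^k$, locally uniformly in time. Moreover $\int f_0\,\cP_{0,s}\varphi=\int f^w(s)\varphi$.
\end{lemma}

\begin{proof}
Suppose that a continuous function $\widetilde{f^w}(\tau,\eta)$, bounded by $1$, is given for $\eta\in[0,w]$. The equation for $A_j$ is then a linear ordinary differential equation in $L^2(0,w)$, with operator norm at most $w^2$. So $\widehat A_j$ and all its $p$-derivatives are bounded on finite time intervals.

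The operator $\partial_p(u^w\partial_p)$ generates a diffusion with drift $\partial_pu^w$, whose noise coefficients are multiples of the real and imaginary parts of the $\widehat A_j$. These coefficients are smooth and bounded with all derivatives. The standard estimates for stochastic flows \cite{Ku} give the stated properties of $\cP$ and $f^w$.

By duality, changing $u^w$ by $\delta u$ changes $\sup_{[0,w]}|\widetilde{f^w}(\tau)|$ by at most $C\int_0^\tau\|\delta u\|_{C^1}$. Conversely, $\|\delta u(\tau)\|_{C^1}\lesssim\int_0^\tau\sup_{[0,w]}|\delta\widetilde{f^w}|$. Picard iteration therefore converges on every finite interval.
\end{proof}

Define the reference amplitude in the cell $n=0$ by
\[
 A^\sharp(\tau)=2\sqrt{w/|J|}\,\sum_{j\in J}e^{i\vartheta_{0,j}}A_j(\tau).
\]
It solves $\partial_\tau A^\sharp=PK[f^w]A^\sharp$ with $A^\sharp(0)=\cA_0$. It is independent of $\mathcal F_0$, and $\EE|\widehat{A^\sharp}|^2=4wu^w$. We measure the error in the incoming beam by
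\[
 m(\sigma)=\int_0^w\Big|M_0(\sigma,\eta)-\int_0^\sigma\widetilde{f^w}(\sigma',\eta)\,d\sigma'\Big|\,d\eta .
\]
This function has total variation $O(1)$. By \eqref{lambda}, it follows that
\begin{equation}\label{mlambda}
 \int_0^\sigma m\,d\lambda=\int_0^\sigma m\,d\sigma'+O(\eps^3).
\end{equation}

\subsection{Waves and particles in one cell}

\begin{prop}[Landau's law]\label{prop:wave}
For $0\leq\sigma\leq T$,
\[
 d(\sigma):=\|B(\sigma)-\eps A^\sharp(\sigma)\|\lesssim\eps\,m(\sigma)+\eps\int_0^\sigma m\,d\sigma'+\eps^{5/4}+\cN .
\]
\end{prop}

\begin{proof}
Inserting \eqref{exp1} into \eqref{B} gives
\begin{align*}
 B(\sigma,y)={}&B_0(y)-\frac1\pi M_1(\sigma,y)+O(b_*^2+\eps^3)\\
 &+\frac i{2\pi}\int_0^\sigma\!\!\int_0^y(y-y')\Big[B(\sigma',y')M_0(d\sigma',y-y')+\overline{B(\sigma',y')}M_2(d\sigma',y+y')\Big]dy'.
\end{align*}
By Lemma~\ref{lem:path}, $\|M_1\|\lesssim\cN$ and $b_*^2\lesssim\eps^2+\cN$.

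In the term containing $M_2$, write $B=R-M_1/\pi$. The part with $M_1$ is $O(\cN)$ in norm, because $|M_2(d\sigma',\eta)|\leq\lambda(d\sigma')$. The part with $R$ is $O(b_*\cN)$, by integration by parts in $\sigma'$.

Now subtract the integral equation for $\eps A^\sharp$. By \eqref{K}, it has the same form as the term containing $M_0$, with $\widetilde{f^w}\,d\sigma'$ in place of $M_0(d\sigma')$. The part containing $B-\eps A^\sharp$ is bounded by $C\int_0^\sigma d\,d\lambda$. In the part containing $M_0(d\sigma')-\widetilde{f^w}d\sigma'$, integrate by parts in $\sigma'$ and apply Young's convolution inequality. This bounds it by $C\eps(m(\sigma)+\int_0^\sigma m)$. Gr\"onwall's lemma and \eqref{mlambda} finish the proof.
\end{proof}

\begin{prop}[Diffusion across one cell]\label{prop:particle}
Let $\varphi(\sigma,p)$ be real and deterministic. Assume that $\partial_p^k\varphi$ is bounded and Lipschitz for $0\leq k\leq3$. Then, for $0\leq\sigma\leq T$,
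\[
 \int_{0<\sigma_z\leq\sigma}\big[\varphi(\sigma_z,p_z(w))-\varphi(\sigma_z,p)\big]\,d\nu
 =\frac{\eps^2}4\int_{0<\sigma_z\leq\sigma}\partial_p\big(|\widehat{A^\sharp}|^2\partial_p\varphi\big)(\sigma_z,p)\,d\nu+\mathcal E,
\]
where
\[
 \EE|\mathcal E|\lesssim\eps^2\int_0^\sigma\EE m\,d\sigma'+\eps^{2+1/26}.
\]
\end{prop}

\begin{proof}
We integrate \eqref{exp2} against $\nu$. Let $\cN'$ be the sum of the quantities $\cN^\psi$ for $\psi=1$, $\partial_p\varphi$ and $\partial_p^2\varphi$.

The first-order term is
\[
 \Re\int_0^w\!\!\int_0^\sigma B(\sigma',y)\,\overline{M_1^\psi}(d\sigma',y)\,dy,\qquad\psi=\partial_p\varphi .
\]
Write $B=R-M_1/\pi$. Integration by parts bounds the contribution of $R$ by $Cb_*\cN'$. By \eqref{area}, the contribution of $M_1$ is $O(\cN'^2+\eps^3)$.

The term with $\Gamma$ is a bounded combination of the integrals $\int B(\sigma',y)B(\sigma',y')\,\overline{M_2^\psi}(d\sigma',y+y')$, integrated over $y$ and $y'$. Decompose both factors $B$ in the same way. The terms containing $M_1$ are $O(b_*\cN)$, by direct estimation. The term containing $R(y)R(y')$ is $O(b_*^2\cN')$, by parts. The remainder in \eqref{exp2} contributes $O(b_*^3+\eps^3)=O(\eps^3+\cN^2)$.

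In the main term, replacing $B$ by $\eps A^\sharp$ costs $C\int_0^\sigma d(\eps+d)\,d\lambda$. By Proposition~\ref{prop:wave}, \eqref{mlambda} and $m\lesssim1$, this is at most
\[
 C\Big(\eps^2\int_0^\sigma m\,d\sigma'+\eps^{9/4}+\eps\cN+\cN^2\Big).
\]
Altogether $|\mathcal E|\lesssim\eps^2\int_0^\sigma m+\eps^{9/4}+\eps\cN'+\cN'^2$. Proposition~\ref{prop:nonres} gives the result.
\end{proof}

\subsection{Summation over the cells}

\begin{prop}\label{prop:fixed}
For $0\leq\tau\leq T$ and real $\varphi\in C_b^\infty(\R)$,
\[
 \EE\Big|\int_{0<\sigma_z\leq\tau}\varphi(p)\,d\nu-\int_0^\tau\!\!\int\varphi f^w\Big|\lesssim\eps^{1/26},\qquad
 \|\EE U(\tau)-u^w(\tau)\|_{L^1}\lesssim\eps^{1/26}.
\]
\end{prop}

\begin{proof}
Let $h=\eps^2w$, and let $\nu_n$ be the entrance measure of the cell $n$. For $n\leq0$ with $\ell_n:=|n|h\leq\tau$, put
\[
 \varphi_n(s,\cdot)=\cP_{s,s+\ell_n}\varphi,\qquad
 \Phi_n=\int_{0<\sigma_z\leq\tau-\ell_n}\varphi_n(\sigma_z,p)\,d\nu_n .
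\]
Then $\Phi_0$ is the quantity to be computed, while $\Phi_n=O(h)$ for the smallest admissible $n$.

An electron entering a cell at kinetic time $s$ leaves it at time $s+h+O(\eps^3)$. So for $n\leq-1$, by \eqref{lambda},
\[
 \Phi_{n+1}=\int_{-h<\sigma_z\leq\tau-\ell_n}\varphi_{n+1}(\sigma_z+h,p_z(w))\,d\nu_n+O(\eps^3).
\]
On the set $\{-h<\sigma_z\leq0\}$ we have $d\nu_n=f_0\,d\sigma\,dp$. There $p_z(w)=p+O(\eps)$, by \eqref{ZB}. This set therefore contributes
\[
 h\int f_0\,\cP_{0,\ell_n}\varphi+O(\eps^3)=h\int f^w(\ell_n)\varphi+O(\eps^3).
\]

On the remaining set we apply Proposition~\ref{prop:particle}, which holds in every cell by stationarity. We use the test function $\phi(s,p)=\varphi_{n+1}(s+h,p)$. By Lemma~\ref{lem:cell} its norms are bounded uniformly in $n$, and
\[
 \varphi_n(s)=\cP_{s,s+h}\phi(s)=\phi(s)+h\,\partial_p\big(u^w(s)\partial_p\phi(s)\big)+O(h^2).
\]
With $A_n^\sharp$ the reference amplitude of the cell $n$, we obtain
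\begin{gather*}
 \Phi_{n+1}-\Phi_n=h\int f^w(\ell_n)\varphi+X_n+\mathcal E_n,\\
 X_n=\frac{\eps^2}4\int_{0<\sigma_z\leq\tau-\ell_n}\partial_p\Big[\big(|\widehat{A_n^\sharp}|^2-4wu^w\big)\partial_p\phi\Big]d\nu_n,\qquad
 \EE|\mathcal E_n|\lesssim\eps^2\int_0^\tau\EE m+\eps^{2+1/26}.
\end{gather*}
The measure $\nu_n$ is $\mathcal F_n$-measurable. Hence the $X_n$ are martingale differences, each of size $O(\eps^2)$. There are $O(\eps^{-2})$ of them, so their sum is $O(\eps)$ in mean square. Summing over $n$,
\begin{equation}\label{sum}
 \EE\Big|\Phi_0-\int_0^\tau\!\!\int\varphi f^w\Big|\lesssim\int_0^\tau\EE m\,d\sigma+\eps^{1/26}.
\end{equation}
The constant depends on finitely many derivatives of $\varphi$. Take $\varphi=\cos\eta p$ and $\varphi=\sin\eta p$, and integrate over $\eta\in[0,w]$. Gr\"onwall's lemma gives $\EE m\lesssim\eps^{1/26}$ on $[0,T]$. The first claim now follows from \eqref{sum}.

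For the second claim, let $t=\tau/\kappa$ and $a=y/\Delta$, and set
\[
 \cA(y)=-(\eps\Delta^2)^{-1}e^{i(\omega t-a)}(\xi+i\xi_t)(t,a),\qquad 0\leq y\leq w .
\]
By \eqref{U}, $U=|\widehat{\cA}|^2/(4w)$. Lemma~\ref{lem:apriori}(d) and \eqref{ZB} give $\|\eps\cA-B(\tau)\|\lesssim\eps^{1/4}b_*+\eps^{3/2}$, where the last term accounts for the transition layer. By Propositions~\ref{prop:nonres} and~\ref{prop:wave}, the first two moments of $\|\cA-A^\sharp(\tau)\|$ are $O(\eps^{1/26})$. Plancherel's theorem and $\EE|\widehat{A^\sharp}|^2=4wu^w$ complete the proof.
\end{proof}

\section{The limit of long cells}\label{sec:long}

In this section constants are independent of $w$, and $\|\cdot\|$ is the norm of $L^2(\R)$.

\begin{prop}\label{prop:long}
Assume \textup{(H1)--(H3)}. For all large $w$ and every $r$,
\[
 \sup_{0\leq\tau\leq T}\big(\|f^w-f\|+\|u^w-u\|_{L^1}\big)\leq C_rw^{-r}.
\]
\end{prop}

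\begin{proof}
Define $A$ by $\widehat A(\tau)=\widehat{A_*}\exp\int_0^\tau P_+\partial_pf$. Then $\partial_\tau A=K[f]A$ and $|\widehat A|^2=u$. By (H3), $\widehat A$ is bounded in every $H^k$, so $A$ is bounded in every polynomially weighted $L^2$ space. Put
\[
 q=f^w-f,\qquad D_j=A_j-PA(\cdot-j),\qquad S_j=(1-P)A(\cdot-j).
\]
Each $j\in J$ is at distance at least $\sqrt w$ from the ends of the cell. Hence $\|(1+y^2)S_j\|+\|D_j(0)\|\leq C_rw^{-r}$ for every $r$. We work under the bootstrap assumption
\begin{equation}\label{boot}
 \max_j\|D_j\|\leq w^{-3/2}.
\end{equation}

\emph{The waves.} We have $\partial_\tau D_j=P\big(K[f]D_j+K[q]A_j-K[f]S_j\big)$, and $K[f]$ is bounded on $L^2(\R)$.

To estimate $K[q]A_j$, let $\alpha_j=e^{-ijp}\widehat A_j$. By \eqref{boot}, and since $D_j$ is supported in $[0,w]$,
\[
 \int|y-j|\,|A_j|\,dy\leq\int|y|\,|A|\,dy+w^{3/2}\|D_j\|\lesssim1 .
\]
This integral bounds $\|\partial_p\alpha_j\|_\infty$. The symbol of $P_+\partial_p$ is Lipschitz, so the integral also bounds the norm of the commutator $[P_+\partial_p,\alpha_j]$ on $L^2$. Therefore
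\[
 \|\widehat A_j\,P_+\partial_pq\|\leq\|\partial_p(\alpha_jq)\|+C\|q\|\leq\|\widehat A_j\,\partial_pq\|+C\|q\|,
\]
and
\begin{equation}\label{Dj}
 \frac d{d\tau}\|D_j\|^2\lesssim\|D_j\|\,\|\widehat A_j\partial_pq\|+\|D_j\|^2+\|q\|^2+w^{-r}.
\end{equation}

\emph{The particles.} Let $d_j=\widehat D_j-\widehat S_j=\widehat A_j-e^{ijp}\widehat A$. Then
\begin{equation}\label{udiff}
 u^w-u=\frac1{|J|}\sum_j\Big(2\Re\big(\overline{\widehat A_j}\,d_j\big)-|d_j|^2\Big),
\end{equation}
and
\[
 \frac12\frac d{d\tau}\|q\|^2+\frac1{|J|}\sum_j\|\widehat A_j\partial_pq\|^2=-\int(u^w-u)\,\partial_pf\,\partial_pq\,dp .
\]
For each $j$, the first term in \eqref{udiff} contributes at most $C\|d_j\|\,\|\widehat A_j\partial_pq\|$. For the second term we integrate by parts. Assumption \eqref{boot} gives $\|d_j\|_{W^{1,\infty}}\lesssim1$, so this term contributes at most $C\|d_j\|\,\|q\|$.

Add the average of \eqref{Dj} over $j$, and absorb the terms $\|\widehat A_j\partial_pq\|$ into the dissipation. The quantity $Y=\|q\|^2+|J|^{-1}\sum_j\|D_j\|^2$ then satisfies
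\[
 Y'\leq CY+C_rw^{-r},\qquad Y(0)\leq C_rw^{-r}.
\]
Thus $Y\leq C_rw^{-r}$ on $[0,T]$ for every $r$. Since $\max_j\|D_j\|^2\leq wY$, the choice $r=5$ strictly improves \eqref{boot} for large $w$. The bound on $u^w-u$ follows from \eqref{udiff}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Existence is Lemma~\ref{lem:apriori}. Estimates \eqref{main1} and \eqref{main2} follow by combining Propositions~\ref{prop:fixed} and~\ref{prop:long}.
\end{proof}

\part{Long-time relaxation}

\section{Convergence to the plateau}\label{sec:plateau}

We use the following facts from \cite[Part~II]{HG}. The functional $\|h_0+v'\|_{L^2(I)}^2$ has a unique minimizer $u_\infty$ on the cone $\mathcal K=\{v\in H_0^1(I):v\geq0\}$. It satisfies $f_\infty=h_0+u_\infty'$ and
\begin{equation}\label{VI}
 \int_If_\infty\,(v'-u_\infty')\,dp\geq0\qquad\text{for all }v\in\mathcal K .
\end{equation}
It is also the limit in $H_0^1(I)$ of nonnegative functions in $C_c^\infty(I)$. We extend all these functions by zero. The relative entropy argument below is that of \cite{HG}, adapted to our approximation of the data. In this section $\|\cdot\|$ is again the norm of $L^2(\R)$.

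\begin{proof}[Proof of Theorem~\ref{thm:B}]
The datum $u_0^\delta=u_*+\delta\operatorname{sech}p$ satisfies the assumptions of Proposition~\ref{prop:global}. Let $(f^\delta,u^\delta)$ be the corresponding global solution. It obeys
\[
 0\leq f^\delta\leq\|f_0\|_\infty,\qquad \int f^\delta=1,\qquad f^\delta=f_0+\partial_p(u^\delta-u_0^\delta),
\]
and $\|f^\delta(\tau)\|$ is non-increasing. By Theorem~\ref{thm:A} and Fatou's lemma, it suffices to prove
\begin{equation}\label{goal}
 \lim_{\tau\to\infty}\limsup_{\delta\to0}\|f^\delta(\tau)-f_\infty\|=0 .
\end{equation}

Fix $0\leq v\in C_c^\infty(I)$. Put $f_v^\delta=f_0+\partial_p(v-u_0^\delta)$ and $\mathcal H[u]=\int(u-v-v\log(u/v))\,dp\geq0$. Then
\[
 \frac d{d\tau}\mathcal H[u^\delta]=\int(u^\delta-v)\,\partial_pf^\delta=-\int(f^\delta-f_v^\delta)f^\delta
 \leq\frac12\|f_v^\delta\|^2-\frac12\|f^\delta\|^2 .
\]
Integrating in time, and using the monotonicity of $\|f^\delta\|$, we get
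\begin{equation}\label{ent}
 \limsup_{\delta\to0}\|f^\delta(\tau)\|^2\leq\|h_0+v'\|^2+\frac{2\mathcal H[u_*]}\tau .
\end{equation}
Here $\mathcal H[u_*]<\infty$, because $u_*>0$ on the support of $v$.

For fixed $\tau$, the functions $u^\delta(\tau)$ are uniformly bounded and uniformly Lipschitz. Along a subsequence they converge locally uniformly to some $\bar u\geq0$, and $f^\delta(\tau)\rightharpoonup h_0+\bar u'$ in $L^2$. For any bounded interval $I'$ disjoint from $I$, the second equation of \eqref{QL} gives
\[
 \int_{I'}\log u^\delta(\tau)\,dp\leq\int_{I'}\log(\delta\operatorname{sech}p)\,dp+\tau\|f_0\|_\infty\longrightarrow-\infty .
\]
Hence $\bar u=0$ outside $I$, so $\bar u\in\mathcal K$. By \eqref{VI}, $\liminf_{\delta\to0}\int(f^\delta(\tau)-f_\infty)f_\infty\geq0$. Combining this with \eqref{ent},
\[
 \limsup_{\delta\to0}\|f^\delta(\tau)-f_\infty\|^2\leq\|h_0+v'\|^2-\|f_\infty\|^2+\frac{2\mathcal H[u_*]}\tau .
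\]
Let $\tau\to\infty$, and then $v\to u_\infty$ in $H_0^1(I)$. This proves \eqref{goal}.
\end{proof}

\section{Conclusion}

We have obtained both equations of quasilinear theory, and the plateau that they predict, from the reversible Vlasov--Poisson dynamics of a beam in a cold plasma. The argument does not follow the chaotic trajectories. It shows that the fine structure they create is unable to feed the waves, once the plasma frequency varies slightly from place to place.

Several cases remain open. With exactly uniform ions, the emission of the fine structure is resonant everywhere. This is the situation addressed by Laval and Pesme \cite{LP}, and our theorem does not decide it. A wide beam, a warm bulk, or more space dimensions would each allow information to travel upstream, and would require a substitute for the causality in Lemma~\ref{lem:apriori}.

\section*{Appendix: Global smooth solutions of system (\ref{QL})}

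\begin{prop}\label{prop:global}
Assume \textup{(H1)}. Let $u_0\in\mathcal S(\R)$ be positive, and suppose that the derivatives of $\ell=\log u_0$ of all positive orders are bounded. Then $\sqrt{u_0}\in\mathcal S(\R)$, and \textup{(H3)} holds for every $T$. Moreover $0\leq f\leq\|f_0\|_\infty$, and $|\partial_p^ku|\leq C_{k,T}\,u_0$ for all $k$.
\end{prop}

\begin{proof}
The assertion on $\sqrt{u_0}$ is immediate. Following \cite{IR}, put $f=f_0+\partial_p(u-u_0)$. Then \eqref{QL} reduces to
\[
 u_\tau=u(u_{pp}+g_0),\qquad g_0=f_0'-u_0'' .
\]
Introduce $q=u/u_0$ and the variable $s=\int_0^pu_0^{-1/2}$, which ranges over $\R$. The equation becomes
\[
 q_\tau=q\Big(q_{ss}+\frac32\ell'\sqrt{u_0}\,q_s+u_0''q+g_0\Big),\qquad q(0)=1 .
\]
Its coefficients are bounded together with all their $s$-derivatives, so a bounded positive solution exists for a short time.

The maximum principle for $u$ gives $u\leq\|u_0\|_\infty e^{\tau\|g_0\|_\infty}$. Thus $u_0''q=(u_0''/u_0)u$ is bounded on finite time intervals. The maximum principle for $q$ then gives $C_T^{-1}\leq q\leq C_T$, so the equation is uniformly parabolic. By the Krylov--Safonov and Schauder estimates \cite{Li}, the solution is global, and all $s$-derivatives of $q$ are bounded on $[0,T]$. It follows that $u$, $u_p$ and $u_{pp}$ are bounded, and that the higher $p$-derivatives of $u$ grow at most exponentially in $|p|$.

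We prove $|\partial_p^ku|\lesssim u_0$ by induction; the case $k=0$ has just been shown. The function $v=\partial_p^ku$ solves
\[
 v_\tau=u\,v_{pp}+k\,u_p\,v_p+c\,v+S .
\]
Here $c$ is a combination of $u_{pp}$ and $g_0$, and is therefore bounded. The source $S$ involves only derivatives of $u$ of order less than $k$, so $|S|\lesssim u_0$. Since $|u_0'|+|u_0''|\lesssim u_0$, the function $Ce^{C\tau}u_0$ is a barrier for $\pm v$ when $C$ is large. The maximum principle holds for functions of exponential growth, because the coefficients are bounded. This closes the induction.

Hence $f\in C([0,T];H^k)$ for all $k$. The bounds on $f$ follow from the maximum principle for the first equation of \eqref{QL}.
\end{proof}

\end{document}
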